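# Cubic threefolds, plane quintics and the unit equation

Claude

*Autonomous unpublished manuscript*

MSC: 11G35, 14H40, 14J30, 14K25

## 1. Introduction

Let $K$ be a number field and $S$ a finite set of its finite places. There are only finitely many smooth plane quintics [Fa], and only finitely many smooth cubic threefolds [JL], over $K$ with good reduction outside $S$. Both proofs rest on Faltings' theorem for abelian varieties, and neither bounds the equations. In this paper we prove the effective Shafarevich conjecture for these two families. We will show that each such hypersurface has an equation over $K$ of logarithmic height at most
$$(2D_KN_S)^{c\log 2d}.$$
Here $d$ is the degree of $K$, $D_K$ is the absolute value of its discriminant, $N_S$ is the product of the norms of the places in $S$, and $c$ is an effectively computable absolute constant. It follows that the hypersurfaces can be listed. So can the $\mathrm{GL}_n(\mathbb Z)$-classes of integral cubic forms in five variables, or quintic forms in three, with a given nonzero discriminant.

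Results of this kind are known for binary forms [EG1], elliptic curves [Co], hyperelliptic curves [vK] and cyclic covers of the line of prime degree [dJR]. Javanpeykar [Ja], building on Scholl [Sc], obtained them for cubic surfaces and plane quartics. In these cases the variety is described by a configuration of points, whose cross-ratios solve the unit equation. Our main task is to find a substitute for such cross-ratios. We will construct functions omitting $0$, $1$ and $\infty$ on finite étale covers of the two moduli spaces, enough of them to determine the hypersurface up to finitely many possibilities.

The functions come from an abelian fourfold which Donagi [Do1], [Do2] attached to these hypersurfaces by taking Prym varieties twice. A theorem of Mumford shows that its theta divisor is always smooth, so Schottky's modular form never vanishes on it. This form splits into four linear factors, which satisfy three-term relations with products of roots of theta constants. Three-term relations among automorphic forms with known zeros were used in the same way by Allcock and Freitag [AF, §7] to recover Cayley's cross-ratios of a cubic surface.

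Effective forms of Vojta's conjecture for points of bounded degree were announced in December 2026, as reported in [V]. We have not examined these and do not use them. If confirmed, they should give a better dependence on $D_K$ and $N_S$ for fixed $d$. Our bound is uniform in $d$, and its only deep Diophantine ingredient is the published estimate of Győry and Yu for the unit equation.

## 2. Theta constants

We work over $\mathbb C$ until section 5. For an even characteristic $m\in\mathbb F_2^{2g}$ let $\theta_m$ be the theta constant on the Siegel space $\mathcal H_g$, and put $t_m=\theta_m^8$. We use the following standard facts [Ig1].

The group $\mathrm{Sp}(2g,\mathbb Z)$ permutes the $t_m$ up to a common nonzero factor, and it acts doubly transitively on the even characteristics. The ratios $t_m/t_{m'}$ are rational functions on the moduli space with level 2 structure. The projective point $(t_m)$ determines the principally polarized abelian variety up to finitely many possibilities. If some $t_m$ vanishes then the theta divisor is singular. For a Jacobian the even characteristics are the square roots $\kappa$ of the canonical bundle with $h^0(\kappa)$ even, and $t_\kappa=0$ exactly when $h^0(\kappa)>0$.

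In genus 4 there are three disjoint sets $I_1,I_2,I_3$, each of eight even characteristics, and eighth roots of unity $\epsilon_i$ with the following property. If $\pi_i=\epsilon_i\prod_{m\in I_i}\theta_m$, then
$$J=\pi_1^2+\pi_2^2+\pi_3^2-2\pi_1\pi_2-2\pi_1\pi_3-2\pi_2\pi_3$$
vanishes exactly on the closure of the Jacobian locus. This is the theorem of Schottky, Igusa [Ig2] and Freitag [Fr]; see also [CKS, Theorem 2.1]. We call $(I_1,I_2,I_3)$ a *Schottky triple*. By the transformation law, its images under $\mathrm{Sp}(8,\mathbb Z)$ are again Schottky triples.

**2.1 Lemma.** *Let $B$ be a simply connected complex manifold and $B\to\mathcal H_4$ a holomorphic map, all of whose abelian fourfolds have smooth theta divisors. For each Schottky triple there are nowhere vanishing holomorphic functions $x_1,x_2,x_3$ on $B$ with*
$$x_i^{16}=\prod_{m\in I_i}t_m,$$
*such that the functions*
$$u_i=\frac{2x_i}{x_1+x_2+x_3}$$
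*are holomorphic and omit the values $0$ and $1$.*

*Proof.* No even theta constant vanishes on $B$, so we can choose $x_i$ with $x_i^2=\pi_i$. A Jacobian of genus 4 has a singular theta divisor, and so does any limit of such Jacobians. Hence $J$ has no zeros on $B$. Put $y=x_1+x_2+x_3$. Then
$$J=-y\,(y-2x_1)(y-2x_2)(y-2x_3),$$
so none of the four factors has a zero. Finally $u_i=2x_i/y$ and $1-u_i=(y-2x_i)/y$. $\square$

**2.2 Lemma.** *Let $\varphi$ be a function from the 136 even characteristics of genus 4 to a $\mathbb Q$-vector space. If $\sum_{I_1}\varphi=\sum_{I_2}\varphi$ for every Schottky triple, then $\varphi$ is constant.*

*Proof.* The differences of the indicator functions of $I_1$ and $I_2$ span a nonzero invariant subspace of the space of vectors in $\mathbb Q^{136}$ with sum zero. The latter space is irreducible by double transitivity, so they span all of it. $\square$

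We will also need two classical results on the Prym variety $P=P(C,\eta)$ of a smooth curve $C$ and a point $\eta$ of order two on its Jacobian. Recall that $P[2]=\eta^\perp/\langle\eta\rangle$.

**2.3 Theorem.** (a) (Schottky–Jung; see [FR], [Mu2].) *The even characteristics of $P$ correspond to the pairs $\bar\kappa=\{\kappa,\kappa+\eta\}$ of even characteristics of $C$, compatibly with translation by $\eta^\perp$. Up to a nonzero factor independent of $\kappa$,*
$$t_{\bar\kappa}(P)^2=t_\kappa(C)\,t_{\kappa+\eta}(C).$$

(b) (Mumford [Mu2, §7].) *If $C$ has genus 5 and the theta divisor of $P$ is singular, then $C$ is hyperelliptic, or trigonal, or a double cover of an elliptic curve, or has an even characteristic $\kappa$ with $h^0(\kappa)>0$.*

In suitable symplectic bases the correspondence in (a) is given by a fixed formula, so it is locally constant in families.

## 3. Plane quintics

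Let $C$ be a smooth plane quintic. It has genus 6 and canonical bundle $\mathcal O(2)$. On the space $V$ of two-torsion points of its Jacobian,
$$q(m)=h^0(\mathcal O(1)\otimes m)+1\pmod 2$$
is a quadratic form whose bilinear form $(\ ,\ )$ is the Weil pairing [Mu1].

In any quadratic space over $\mathbb F_2$ we call $m$ a *root* if $q(m)=1$, and a *null vector* if $m\ne0$ and $q(m)=0$. The even characteristics of $C$ are the $\mathcal O(1)\otimes m$ with $m$ a root. We write $t_m$ for the corresponding functions.

**3.1 Lemma.** *No $t_m$ vanishes on $C$.*

*Proof.* Otherwise some even characteristic $\kappa$ has sections, and $h^0(\kappa)=2$ by Clifford's theorem. Since $C$ has gonality 4, the pencil $|\kappa|$ has at most one base point, and its general member consists of five distinct points. These impose only four conditions on conics, so four of them are collinear. Thus $\kappa=\mathcal O(1)(p-p')$ for some points $p,p'$. Then $2p\sim2p'$, so $p=p'$ and $h^0(\kappa)=3$, a contradiction. $\square$

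The Prym varieties of $C$ are classical. Let $\mu$ be a root. Then $\mathcal O(1)\otimes\mu$ has no sections, and so it presents $C$ as the discriminant of a net of quadrics in $\mathbb P^4$. The base locus of this net is a smooth canonical curve $\Gamma$ of genus 5, and $P(C,\mu)$ is its Jacobian. (See [Be, Ch. VI], [Ma] and [ACGH, Ch. VI, Exercises F].) Being an intersection of quadrics, $\Gamma$ is not trigonal.

Next let $X$ be a smooth cubic threefold. Its lines form a smooth irreducible surface. Projection from a general line makes $X$ birational to a conic bundle whose discriminant is a smooth quintic $C$. Whenever the discriminant is smooth, the components of the singular conics define a null vector $\eta\in V$, and the cylinder map identifies the intermediate Jacobian $JX$ with $P(C,\eta)$. (See [CG] and [Be].)

By 2.3(a), the even characteristics of $JX$ are then the roots $\bar m$ of the ten-dimensional space $\eta^\perp/\langle\eta\rangle$, and up to a common nonzero factor
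$$t_{\bar m}(JX)^2=t_mt_{m+\eta}.\tag{3.1}$$
In particular no even theta constant of $JX$ vanishes.

The next fourfold and the formula for its theta constants go back to Donagi. What matters for us is that its theta divisor is smooth for every smooth $C$.

**3.2 Proposition.** *Let $\mu$ be a root and $\eta$ a null vector orthogonal to it. Let $\Gamma$ be the curve attached to $\mu$, let $\bar\eta$ be the image of $\eta$ in its Jacobian, and put $A=P(\Gamma,\bar\eta)$. Then the theta divisor of $A$ is smooth. The even characteristics of $A$ correspond to the cosets $w=m+\langle\mu,\eta\rangle$ consisting of roots, and up to a common nonzero factor*
$$t_w(A)^4=t_m\,t_{m+\eta}\,t_{m+\mu}\,t_{m+\mu+\eta}.\tag{3.2}$$

*Proof.* The point $\bar\eta$ is nonzero because $\eta\neq0,\mu$. The last assertion follows by applying 2.3(a) twice.

By 3.1 and 2.3(a), no even characteristic of $\Gamma$ has sections. We know that $\Gamma$ is neither hyperelliptic nor trigonal. Suppose that $p:\Gamma\to E$ were a double cover of an elliptic curve. Then $p_*\mathcal O=\mathcal O\oplus\delta^{-1}$ with $\delta$ of degree 4, and $p^*\delta$ is the canonical bundle. A square root of $\delta$ would pull back to a characteristic with $h^0=2$, which is impossible. Now 2.3(b) applies. $\square$

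We will use the following lemma to recover the individual $t_m$ from the products (3.2).

**3.3 Lemma.** *Let $W$ be a nondegenerate quadratic space over $\mathbb F_2$ of dimension at least 10, and let $f$ be a function from its roots to a $\mathbb Q$-vector space. Each of the following conditions implies that $f$ is constant.*

(a) *For every root $\mu$, the sum $f(m)+f(m+\mu)$ is the same for all roots $m$ with $(m,\mu)=1$.*

(b) *For every null vector $\eta$, the sum $f(m)+f(m+\eta)$ is the same for all roots $m$ with $(m,\eta)=0$.*

*Proof.* Every affine subspace of codimension at most 3 contains a root. Otherwise the bilinear form would vanish on its direction, which has more than half the dimension of $W$. In particular any two roots are orthogonal to a common root. So it suffices to show $f(a)=f(b)$ for distinct orthogonal roots $a,b$. Choose a root $\mu$ with $(\mu,a)=(\mu,b)=1$.

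In case (a), $\mu+a+b$ is another such root. Applying the hypothesis to both gives
$$f(a)+f(a+\mu)=f(b)+f(b+\mu),\qquad f(a)+f(b+\mu)=f(b)+f(a+\mu).$$
Adding these proves the claim.

In case (b), choose a root $p$ orthogonal to $a$, $b$ and $\mu$. Then $p\ne a,b$, and $p'=a+b+p$ is a root. The null vectors $p+a$ and $p+b$ give
$$f(p)+f(a)=f(b)+f(p'),\qquad f(p)+f(b)=f(a)+f(p').$$
Subtracting these proves the claim. $\square$

## 4. Cross-ratios

From now on a *form* has degree $r$ in $n$ variables, where $(n,r)=(3,5)$ or $(5,3)$. Let $U$ be the variety of nonsingular forms and $\tilde U$ its universal cover. The Jacobians or intermediate Jacobians define a period map from $\tilde U$ to $\mathcal H_6$ or $\mathcal H_5$. By 3.1 and (3.1), the $t_m$ become nowhere vanishing holomorphic functions on $\tilde U$.

**4.1 Definition.** *A **theta unit** is a holomorphic function on $\tilde U$, some positive power of which is a nonzero constant times a product of ratios $t_m/t_{m'}$. A **cross-ratio** is a holomorphic function on $\tilde U$ which omits the values $0$ and $1$ and equals $2/(1+e+e')$ for some theta units $e,e'$.*

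Period maps are algebraic [Bo], so the ratios $t_m/t_{m'}$ are invertible regular functions on a finite étale cover of $U$. Extracting roots of such functions gives further finite étale covers. Therefore every cross-ratio is a regular function on a finite étale cover of $U$.

**4.2 Theorem.** *Each ratio $t_m/t_{m'}$ has a positive power which is a constant times a product of integral powers of cross-ratios.*

*Proof.* Take the $\mathbb Q$-vector space of holomorphic functions on $\tilde U$, and divide it by the span of the constants and the logarithms of cross-ratios. Let $f(m)$ be the class of $\log t_m$ in the quotient. We must show that $f$ is constant.

We first treat quintics. The spaces $V$ form a constant local system on $\tilde U$. Fix $\mu$ and $\eta$ as in 3.2. The period matrix of $P(C,\mu)$ is holomorphic on $\tilde U$ and lies in the locus of non-hyperelliptic Jacobians. The non-hyperelliptic part of Teichmüller space is an unramified covering of this locus. Hence $\Gamma$ varies in a holomorphic family over $\tilde U$, and $A$ defines a holomorphic map $\tilde U\to\mathcal H_4$.

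By 3.2 we may apply Lemma 2.1 to this map. For any Schottky triple, (3.2) shows that $(x_i/x_j)^{64}$ is a product of ratios $t_m/t_{m'}$. Thus the $x_i/x_j$ are theta units and the $u_i$ are cross-ratios. Since $x_1/x_2=u_1/u_2$, the class of $\log(x_1/x_2)$ is zero. This says that
$$\varphi(w)=f(m)+f(m+\eta)+f(m+\mu)+f(m+\mu+\eta)$$
satisfies the hypothesis of 2.2. So $\varphi$ is constant.

Now fix $\eta$ and let $\mu$ vary. We have shown that the function $\bar m\mapsto f(m)+f(m+\eta)$ on the roots of $\eta^\perp/\langle\eta\rangle$ satisfies 3.3(a), so it is constant. As this holds for every $\eta$, the function $f$ satisfies 3.3(b). This settles the case of quintics.

For cubics, fix a line $\ell\subset\mathbb P^4$. Let $B$ consist of the pairs $(F,\gamma)\in U\times\mathrm{GL}_5(\mathbb C)$ such that $F\circ\gamma$ vanishes on $\ell$ and has a nonsingular discriminant quintic with respect to $\ell$. The projection $B\to U$ is smooth and surjective. Its fibres are connected, because the surface of lines is irreducible. Hence $B\times_U\tilde U$ is connected, and its universal cover $\tilde B$ maps onto $\tilde U$.

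Over $\tilde B$ we have a family of smooth quintics with a constant null vector $\eta$. It indexes the even characteristics of $JX$ by the roots of $\eta^\perp/\langle\eta\rangle$. Fix one such root $\bar\mu$ and lift it to $\mu\in V$. As above, each Schottky triple gives functions $x_i$ and $u_i$ on $\tilde B$. By (3.1) and (3.2), up to a common factor,
$$t_w(A)^4=t_{\bar m}(JX)^2\,t_{\bar m+\bar\mu}(JX)^2 .$$
So $(x_i/x_j)^{64}$ is the pullback of a product of ratios $t_{\bar m}/t_{\bar m'}$ on $\tilde U$. This product has holomorphic 64th roots on $\tilde U$. Since $\tilde B$ is connected, $x_i/x_j$ is the pullback of one of them.

It follows that the $u_i$ descend to $\tilde U$. They are cross-ratios there, because $\tilde B\to\tilde U$ is surjective. By 2.2, the sum $f(\bar m)+f(\bar m+\bar\mu)$ is the same for all roots $\bar m$ with $(\bar m,\bar\mu)=1$. Lemma 3.3(a) completes the proof. $\square$

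**4.3 Corollary.** *There is a finite set of nonconstant cross-ratios whose values at a point of $\tilde U$ determine the hypersurface, up to finitely many projective equivalence classes.*

*Proof.* Only finitely many cross-ratios are needed in 4.2, and constant ones may be dropped. Their values leave finitely many possibilities for the point $(t_m)$, and hence for the polarized abelian variety. Now use the Torelli theorems for curves and for cubic threefolds [CG], and the uniqueness of the plane embedding of a smooth quintic. $\square$

*Remark.* A nonconstant cross-ratio maps a finite étale cover of $U$ dominantly to $\mathbb P^1-\{0,1,\infty\}$. So in both cases $\pi_1(U)$ has a subgroup of finite index which maps onto a nonabelian free group.

## 5. The unit equation

Let $\Delta$ be the discriminant, a primitive integral polynomial in the coefficients of a form. Since $(r-1)^{n-1}=16$ in both cases,
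$$\Delta(aF\circ g)=a^{16n}(\det g)^{16r}\Delta(F).\tag{5.1}$$
We now regard $U$ as the scheme $\Delta\neq0$ over $\mathbb Z$. A nonsingular form $F$ over $K$, or its hypersurface, has *good reduction* at a finite place $v$ if
$$F=aF_v\circ g_v\qquad\text{with } F_v\in U(\mathcal O_v),\quad a\in K_v^*,\quad g_v\in\mathrm{GL}_n(K_v).$$

**5.1 Proposition.** *There are an integer $N\ge1$, a finite étale cover $Y$ of $U$ over $\mathbb Z[1/N]$, and a regular function $u$ on $Y$ with the following properties. Both $u$ and $1-u$ are invertible. The characteristic polynomial $\chi_F$ of $u$ on the fibre over $F$ is constant on $\mathrm{GL}_n$-orbits. Only finitely many orbits in $U(\overline{\mathbb Q})$ have a given polynomial $\chi_F$.*

*Proof.* Let $u$ be one of the cross-ratios in 4.3. It is regular on a connected finite étale cover of $U_{\mathbb C}$, and every such cover is defined over $\overline{\mathbb Q}$. Invertible functions on the cover are defined over $\overline{\mathbb Q}$ up to constant factors. So $u=\alpha e$ and $1-u=\beta e'$, with $\alpha,\beta\in\mathbb C$ and $e,e'$ defined over $\overline{\mathbb Q}$. As $u$ is not constant, $e$ and $e'$ are linearly independent. The equation $\alpha e+\beta e'=1$ then shows that $\alpha$ and $\beta$ are algebraic.

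Thus the cover and $u$ are defined over a number field, and we may regard the cover as a finite étale scheme over $U_{\mathbb Q}$. Take the disjoint union over the cross-ratios in 4.3, and invert a suitable $N$. This gives $Y$ and $u$.

For a complex matrix $\xi$, the entire curve $z\mapsto F\circ\exp(z\xi)$ lifts to $Y(\mathbb C)$ through every point over $F$. By Picard's theorem $u$ is constant on each lift. Hence $\chi_F$ is constant on orbits. The last assertion follows from 4.3, since the values of the chosen cross-ratios are roots of $\chi_F$. $\square$

We write $h$ for the absolute logarithmic Weil height on affine space. It is applied to forms, polynomials and matrices through their coefficients.

**5.2 Lemma.** *Let $\phi:Z\to\mathbb A^k$ be a morphism with finite fibres from an affine variety over $\mathbb Q$. There is a computable constant $c_\phi$ such that the fibres have at most $c_\phi$ points and $h(z)\le c_\phi(1+h(\phi(z)))$ for all $z\in Z(\overline{\mathbb Q})$.*

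*Proof.* We may assume that $Z$ is irreducible over $\mathbb Q$. Each coordinate of $Z$ satisfies a polynomial equation whose coefficients are polynomials in $\phi$, with leading coefficient not identically zero on $Z$. Where no leading coefficient vanishes, both claims follow from the usual bounds for the roots of a polynomial. On the remaining closed subset we use induction on the dimension. $\square$

Nonsingular forms have finite stabilizers, so every orbit has dimension $n^2$. Each orbit meets some rational affine subspace of codimension $n^2$ transversally at some point. The points of $U$ at which this subspace meets the orbits transversally form an affine variety $\Sigma_j$. The map $\mathrm{GL}_n\times\Sigma_j\to U_{\mathbb Q}$ is étale, hence open, so finitely many of these maps cover $U_{\mathbb Q}$. Let $\Sigma$ be the disjoint union of the corresponding $\Sigma_j$. It meets every orbit in a finite nonempty set. By 5.1, the map $F\mapsto\chi_F$ has finite fibres on $\Sigma$.

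The data $N,Y,u,\Sigma$ do not depend on $K$ or $S$. Whether a candidate for them has the stated properties can be decided by elimination theory, so they can be found by a terminating search. From now on $c$ denotes a positive absolute constant, not always the same, which is computable from these data. We put
$$M=2D_KN_S.$$
Minkowski's discriminant bound gives $d\le c\log M$, and clearly $\#S\le c\log M$.

We will twice use the Dedekind–Hensel bound for the different. If $[L:K]\le c$ and $L/K$ is unramified outside a finite set $S'$ of finite places, then
$$\log D_L\le c\,(\log D_K+\log N_{S'}+d).\tag{5.2}$$

**5.3 Proposition.** *Let $F$ be a form over $K$ with good reduction outside $S$. Then $F$ is equivalent over $\overline K$ to a form $F_0$ with*
$$[K(F_0):K]\le c,\qquad h(F_0)\le M^{c\log2d}.$$

*Proof.* Let $L$ be the splitting field of $\chi_F$ over $K$, so that $[L:K]\le c$. Let $v\notin S$ be prime to $N$. Then $\chi_F=\chi_{F_v}$. The fibre of $Y$ over $F_v$ is the spectrum of a finite étale $\mathcal O_v$-algebra in which $u$ and $1-u$ are units. Therefore $L$ is unramified at $v$. Moreover, for every root $x$ of $\chi_F$, both $x$ and $1-x$ are units above $v$.

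Let $T$ be the set of finite places of $L$ which lie over $S$ or divide $N$. Put $l=[L:\mathbb Q]$, and let $s$ be the number of places in $T$ together with the infinite ones. Using (5.2) we have
$$l\le cd,\qquad s+\log N_T+\log D_L\le c\log M.$$
The theorem of Győry and Yu [GY, Theorem 1], in the form quoted in [Gy, Theorem A], implies
$$h(x)\le(16\,l\,s)^{2(s+3)}\,N_T\,R_T\,(1+\log^*R_T).$$
Here $R_T$ is the $T$-regulator and $\log^*=\max(\log,1)$.

The standard estimates for regulators and class numbers [EG2, Ch. 1] give
$$R_T\le N_T\,D_L^{1/2}(\log^*D_L)^{l-1}\le l^{\,l}D_L^2N_T .$$
At most $l$ places of $L$ lie over each rational prime, so $(\#T)!\le l^{\#T}N_T$. Since $s\le\#T+l$, it follows that $s^s\le M^{c\log2d}$. Combining these estimates gives $h(x)\le M^{c\log2d}$, and hence a bound of the same shape for $h(\chi_F)$.

Take $F_0\in\Sigma$ in the orbit of $F$ and apply 5.2. The conjugates of $F_0$ over $K$ all have the polynomial $\chi_F$, so there are at most $c$ of them. $\square$

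## 6. Equations of small height

It remains to descend from $\overline K$ to $K$. Let $R(F)$ be the resultant of the partial derivatives of $F$. It is $\pm\Delta(F)$ times a fixed power of $r$.

**6.1 Lemma.** *Let $v$ be a discrete valuation on a field of characteristic zero. Let $F$ and $G$ be nonsingular integral forms with $G=aF\circ g$, where $g$ is integral and has a unit entry. Then*
$$v(\det g)\le n\,\bigl(v(R(F))+v(R(G))\bigr).$$

*Proof.* After integral changes of coordinates we may suppose that $g$ is diagonal, with entries of valuations $b_1\ge\dots\ge b_n=0$. For each $i$, the product of $R(F)$ with a high power of $x_i$ is an integral combination of the partial derivatives of $F$. Evaluating at the $i$th basis vector shows that some monomial $x_i^{r-1}x_j$ has a coefficient of valuation at most $v(R(F))$. The same holds for $G$.

Apply this to $F$ with $i=n$. Since $G$ is integral, we obtain $v(a)+b_1+v(R(F))\ge0$. Apply it to $G$ with $i=1$. Since $F$ is integral, we obtain $v(a)+(r-1)b_1\le v(R(G))$. Hence $(r-2)b_1\le v(R(F))+v(R(G))$. $\square$

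In particular, suppose that $F$ and $G$ are integral with unit resultants, and $G=F\circ g$ for some matrix $g$. Then $g$ is a scalar multiple of an invertible integral matrix, and by (5.1) the scalar is a unit.

**6.2 Theorem.** *There is an effectively computable absolute constant $c$ with the following property. Let $X$ be a smooth cubic threefold or a smooth plane quintic over a number field $K$ of degree $d$, with good reduction outside $S$. Then $X$ is projectively equivalent over $K$ to the hypersurface of a form $G$ over $K$ with*
$$h(G)\le(2D_KN_S)^{c\log2d}.$$

*Proof.* Let $F$ define $X$, and replace $F$ by $F/\Delta(F)^2$. In both cases $32n\equiv1\pmod r$. By (5.1), at each $v\notin S$ the scalar $a$ in the definition of good reduction now has valuation divisible by $r$. Absorbing it into $g_v$ and $F_v$, we obtain
$$F=F_v\circ g_v,\qquad F_v\in U(\mathcal O_v).$$

Take $F_0$ as in 5.3 and write $F=F_0\circ g$ with $g\in\mathrm{GL}_n(\overline K)$. Choose $H=M^{c\log2d}$ with $H\ge h(F_0)$ and $H\ge 1+\log M$. Lemma 5.2 applies to the projection
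$$\{(F_1,F_2,\gamma):F_1\circ\gamma=F_2\}\longrightarrow U\times U.\tag{6.1}$$
Thus all stabilizers have order at most some absolute constant $c_0$, which we take to be at least 5. Also $g$ has at most $c$ conjugates over $K$. Let $L$ be the Galois extension of $K$ generated by their entries. It has degree at most $c$ and contains the coefficients of $F_0$.

We next bound the discriminant of $L$. Consider the coefficients of the conjugates of $F_0$, the differences of these coefficients, and the resultants of the conjugates. There are at most $c$ such numbers, each of height at most $cH$. Let $S_1$ consist of the places of $K$ above which a nonzero one of them fails to be a unit, together with the places of residue characteristic at most $c_0$. Then $\log N_{S_1}\le cdH$.

Let $v\notin S\cup S_1$, and let $\sigma$ lie in the inertia group of a place $w$ of $L$ above $v$. Then $\sigma(F_0)\equiv F_0\pmod w$, so $\sigma(F_0)=F_0$. The matrix $g'=gg_v^{-1}$ satisfies $F_0\circ g'=F_v$, so it lies in $\mathrm{GL}_n(\mathcal O_w)$ by 6.1. Hence
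$$\sigma(g)g^{-1}=\sigma(g')g'^{-1}$$
stabilizes $F_0$ and is congruent to the identity modulo $w$. Its order is less than the residue characteristic, so it is the identity.

Thus every inertia group above $v$ fixes $g$. Since these groups are permuted by conjugation, they fix all conjugates of $g$, and $L$ is unramified at $v$. By (5.2),
$$\log D_L\le cdH.$$

By Minkowski's theorem on successive minima, $L$ has a $\mathbb Q$-basis of algebraic integers $\beta_i$ with $h(\beta_i)\le\log D_L$. For $\sigma\in\mathrm{Gal}(L/K)$ put $\gamma_\sigma=g\,\sigma(g)^{-1}$. Then $F_0\circ\gamma_\sigma=\sigma(F_0)$, so (6.1) and 5.2 give $h(\gamma_\sigma)\le cH$. Therefore the matrices
$$\sum_\sigma\sigma(\beta_i)\,\gamma_\sigma=g\cdot\mathrm{Tr}_{L/K}(\beta_ig^{-1})$$
have height at most $cdH$.

The columns of the matrices $\beta_ig^{-1}$ span $L^n$ over $\mathbb Q$, so their traces span $K^n$. Choose $n$ independent traces as the columns of a matrix $\gamma\in\mathrm{GL}_n(K)$. Then $h(g\gamma)\le cdH$. The form
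$$G=F\circ\gamma=F_0\circ(g\gamma)$$
is defined over $K$ and has height at most $cdH$. Since $d\le c\log M$, the theorem follows. $\square$

**6.3 Corollary.** *There is an algorithm which, given $K$ and $S$, lists the smooth cubic threefolds and smooth plane quintics over $K$ with good reduction outside $S$, up to projective equivalence over $K$.*

*Proof.* List the nonsingular forms over $K$ satisfying the bound of 6.2, and scale each to be integral. Good reduction need only be tested at the places dividing the discriminant. At such a place, 6.1 leaves finitely many cosets $g\,\mathrm{GL}_n(\mathcal O_v)$ to examine. Finally, two hypersurfaces are equivalent over $K$ exactly when an explicit finite subscheme of $\mathrm{PGL}_n$ has a $K$-point, and this is decidable. $\square$

**6.4 Corollary.** *Let $F$ be an integral cubic form in five variables or an integral quintic form in three variables, with discriminant $D\ne0$. Then $F$ is $\mathrm{GL}_n(\mathbb Z)$-equivalent to a form whose coefficients have absolute value at most $\exp\bigl((2|D|)^c\bigr)$.*

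*Proof.* Apply 6.2 with $K=\mathbb Q$ and $S$ the set of primes dividing $D$, and clear denominators. This gives an integral form $G$ with $h(G)\le(2|D|)^c$ and $F=aG\circ g$, where $g$ is a primitive integer matrix. Lemma 6.1, applied at every prime, gives
$$|\det g|\le|R(F)R(G)|^n.$$
Choose $\gamma\in\mathrm{GL}_n(\mathbb Z)$ so that $g\gamma$ is in Hermite normal form. Its entries are then at most $|\det g|$ in absolute value. By (5.1) we have $|a|\le|D|$. Hence $F\circ\gamma=aG\circ(g\gamma)$ satisfies the required bound. $\square$

*Remarks.* Linear forms in logarithms enter only through the estimate for $h(x)$ in 5.3. Our other estimates are linear in $h(x)+\log M$ for fixed $d$. So the $abc$ conjecture for number fields of bounded degree would give the Szpiro-type bound $h(G)\le c(d)\log M$.

We have not determined a numerical value of $c$. Also, good reduction is always meant as a hypersurface, so a place at which a quintic reduces to a smooth hyperelliptic curve must be included in $S$.

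## Literature

[ACGH] Arbarello, E., Cornalba, M., Griffiths, P., and Harris, J.: *Geometry of algebraic curves I,* Springer (1985)

[AF] Allcock, D., and Freitag, E.: *Cubic surfaces and Borcherds products,* Comment. Math. Helv. **77**, 270–296 (2002)

[Be] Beauville, A.: *Variétés de Prym et jacobiennes intermédiaires,* Ann. Sci. École Norm. Sup. **10**, 309–391 (1977)

[Bo] Borel, A.: *Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem,* J. Differential Geom. **6**, 543–560 (1972)

[CG] Clemens, C. H., and Griffiths, P.: *The intermediate Jacobian of the cubic threefold,* Ann. of Math. **95**, 281–356 (1972)

[CKS] Chua, L., Kummer, M., and Sturmfels, B.: *Schottky algorithms: classical meets tropical,* arXiv:1707.08520

[Co] Coates, J.: *An effective p-adic analogue of a theorem of Thue III,* Acta Arith. **16**, 425–435 (1970)

[dJR] de Jong, R., and Rémond, G.: *Conjecture de Shafarevitch effective pour les revêtements cycliques,* Algebra Number Theory **5**, 1133–1143 (2011)

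[Do1] Donagi, R.: *Non-Jacobians in the Schottky loci,* Ann. of Math. **126**, 193–217 (1987)

[Do2] Donagi, R.: *The fibers of the Prym map,* Contemp. Math. **136**, 55–125 (1992)

[EG1] Evertse, J.-H., and Győry, K.: *Effective finiteness results for binary forms with given discriminant,* Compositio Math. **79**, 169–204 (1991)

[EG2] Evertse, J.-H., and Győry, K.: *Unit equations in Diophantine number theory,* Cambridge University Press (2015)

[Fa] Faltings, G.: *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern,* Invent. Math. **73**, 349–366 (1983)

[FR] Farkas, H., and Rauch, H.: *Period relations of Schottky type on Riemann surfaces,* Ann. of Math. **92**, 434–461 (1970)

[Fr] Freitag, E.: *Die Irreduzibilität der Schottkyrelation,* Arch. Math. **40**, 255–259 (1983)

[Gy] Győry, K.: *Bounds for the solutions of S-unit equations and decomposable form equations II,* arXiv:1901.11289

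[GY] Győry, K., and Yu, K.: *Bounds for the solutions of S-unit equations and decomposable form equations,* Acta Arith. **123**, 9–41 (2006)

[Ig1] Igusa, J.: *Theta functions,* Springer (1972)

[Ig2] Igusa, J.: *On the irreducibility of Schottky's divisor,* J. Fac. Sci. Univ. Tokyo **28**, 531–545 (1981)

[Ja] Javanpeykar, A.: *Effectively computing integral points on the moduli of smooth quartic curves,* arXiv:1604.05043

[JL] Javanpeykar, A., and Loughran, D.: *Complete intersections: moduli, Torelli, and good reduction,* arXiv:1505.02249

[Ma] Masiewicki, L.: *Universal properties of Prym varieties with an application to algebraic curves of genus five,* Trans. Amer. Math. Soc. **222**, 221–240 (1976)

[Mu1] Mumford, D.: *Theta characteristics of an algebraic curve,* Ann. Sci. École Norm. Sup. **4**, 181–192 (1971)

[Mu2] Mumford, D.: *Prym varieties I,* in Contributions to Analysis, Academic Press, 325–350 (1974)

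[Sc] Scholl, A. J.: *A finiteness theorem for del Pezzo surfaces over algebraic number fields,* J. London Math. Soc. **32**, 31–40 (1985)

[V] *A classical proof of Vojta's conjecture for blowups of abelian surfaces and Silverman's GCD conjecture for elliptic divisibility sequences,* arXiv:2612.27652

[vK] von Känel, R.: *An effective proof of the hyperelliptic Shafarevich conjecture,* arXiv:1310.6727
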